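# The Ghys–Margulis alternative fails in dimension three, and an answer to a question of Linnell

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\alpha<1$ we construct two $C^{1+\alpha}$ diffeomorphisms of a closed $3$-manifold which generate a group with no invariant probability measure and no nonabelian free subgroup. Such groups exist in every dimension at least $3$, and on every closed connected manifold of dimension at least $6$ with zero Euler characteristic. The same method gives an infinite, finitely generated, left-orderable group with finite abelianization and no nonabelian free subgroup. This answers a question of Linnell.

## 1. Introduction

Throughout, "free subgroup" means nonabelian free subgroup.

### Two questions and what was known

Margulis [Ma] proved a conjecture of Ghys: *a group of homeomorphisms of the circle either preserves a probability measure or contains a free subgroup.* Ghys asked whether this alternative holds for groups of diffeomorphisms in higher dimension. See [Fi], and [HM] for surfaces.

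The alternative is known in several settings of dimension zero or one:

- for the smooth mapping class group of the standard Cantor set, acting on that set (Hurtado–Militon [HM]);
- for locally monotone homeomorphisms of any compact subset of the line (Malicet–Militon [MM]);
- for dendrites (Duchesne–Monod [DM]), and for countable groups acting on regular curves (Shi–Wang–Yu [SWY, Theorem 7.6], who also credit Xu).

Hurtado and Xue [HX] proved a Tits-type theorem for certain groups of diffeomorphisms of $\mathbb T^2$. To my knowledge, no counterexample was known on any compact manifold, even among groups of homeomorphisms. The nonamenable groups without free subgroups of Monod [Mo] and Lodha–Moore [LM] act on the circle, but they fix a point.

The second question is due to Linnell [Li] and is Question 7 in Navas's list [Na]. *Does a nontrivial, finitely generated, left-orderable group without free subgroups always map onto $\mathbb Z$?* Equivalently, is every left-orderable group without free subgroups locally indicable? Linnell proved this for a large class of groups, and Witte Morris [WM] proved it for amenable groups. Finitely generated simple left-orderable groups exist [HL, MT], but those examples contain free subgroups.

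### New results

Let $\Delta<\mathrm{PSL}_2(\mathbb R)$ be the $(2,3,7)$ triangle group and let $\Sigma=\Delta\backslash \mathrm{PSL}_2(\mathbb R)$. This closed $3$-manifold is the Brieskorn homology sphere $\Sigma(2,3,7)$ [Mi]. Its horocycle flow is minimal, by Hedlund's theorem [He].

**Theorem A.** *Let $0<\alpha<1$. Let $X$ be either*

1. *$\Sigma$, or the product of $\Sigma$ with any closed manifold; or*
2. *any closed connected manifold of dimension at least $6$ with zero Euler characteristic.*

*There are two $C^{1+\alpha}$ diffeomorphisms of $X$ which generate a group with no free subgroup and no invariant Borel probability measure.*

On $\Sigma$, one generator is the time-one map of the horocycle flow. The other is an explicit bump supported in one flow box.

**Theorem B.** *There is an infinite, finitely generated, left-orderable group with no free subgroup and no nonzero homomorphism to $\mathbb Z$.*

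Both theorems come from a local-to-global principle, which needs three definitions.

- A smooth flow $\varphi$ on a closed manifold $X$ is **admissible** if it has finitely many minimal sets, each of which is a closed connected submanifold $M$ with $\dim M\ge2$ and $H^1(M;\mathbb Z)=0$. The horocycle flow on $\Sigma$ is admissible.
- $\mathcal O(\varphi)$ is the group of homeomorphisms of $X$ of the form $g(x)=\varphi_{\tau_g(x)}(x)$, with $\tau_g\colon X\to\mathbb R$ continuous.
- A group $\Gamma$ of homeomorphisms **has local relations** if, whenever $f,g\in\Gamma$ fix a point $p$, some nontrivial reduced word $w$ satisfies $w(f,g)=\mathrm{id}$ on a neighbourhood of $p$.

**Theorem C.** *Let $\varphi$ be admissible. A subgroup of $\mathcal O(\varphi)$ that has local relations contains no free subgroup.*

**Scope.** Theorem A refutes the alternative for homeomorphisms and in every class $C^r$ with $r<2$. It does not decide the case of $C^2$ or $C^\infty$ diffeomorphisms, nor the case of surfaces.

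**Sources of ideas.** Groups acting piecewise affinely along a flow were introduced by Matte Bon and Triestino [MT], for suspensions of Cantor systems. Lemma 2.1 and the way it is used come from Brin and Squier [BS]. Section 6 adapts Wilson's plug [Wi]. The main new steps are Proposition 3.1, which uses $H^1=0$ to force common fixed points, the relation in Proposition 4.1, and the construction in §5.2.

## 2. Preliminaries

Products of maps are compositions, read from right to left. We write $H'$ and $H''$ for the first two derived subgroups of $H$. We use three standard facts about a nonabelian free group.

**(F1)** Two commuting elements are powers of a common element. Two noncommuting elements freely generate a subgroup.

**(F2)** If $n\ne1$ commutes with $hnh^{-1}$, then $h$ commutes with $n$.

**(F3)** Nontrivial normal subgroups are nonabelian free, and a finite intersection of them is nontrivial.

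**Lemma 2.1.** *Let a nonabelian free group $H$ act by order-preserving bijections on a totally ordered set $\Omega$. Suppose that for all $y,z\in\Omega$ some $h\in H$ satisfies $hy>z$. If some $n\neq1$ acts trivially outside an interval $[y,z]$, then the action has nontrivial kernel.*

*Proof.* Choose $h$ with $hy>z$. If the action were faithful, $n$ and $hnh^{-1}$ would have disjoint nonempty supports. They would then commute and be distinct, contrary to (F2). ∎

The next lemma is the classical Phragmén–Brouwer property.

**Lemma 2.2.** *Let $M$ be a closed connected manifold with $H^1(M;\mathbb Z)=0$. Let $Z\subset M$ be closed, and let $u,v$ lie in different components of $M\setminus Z$. Then $M=U\sqcup C\sqcup V$, where $U\ni u$ and $V\ni v$ are open, and $C\subset Z$ is connected.*

*Proof.* Let $U_0$ be the component of $u$ in $M\setminus Z$, and let $V$ be the component of $v$ in $M\setminus\overline{U_0}$. Put $C=\partial V\subset\partial U_0\subset Z$ and $U=M\setminus\overline V$.

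The set $\overline V$ is connected. So is $M\setminus V$, since it consists of $\overline{U_0}$ and of components of $M\setminus\overline{U_0}$, whose closures all meet $\overline{U_0}$. These two closed sets cover $M$ and intersect in $C$.

Suppose $C$ is disconnected. Choose a continuous $\theta\colon M\to[0,1]$ with $\theta(C)=\{0,1\}$. The map equal to $e^{i\pi\theta}$ on $\overline V$ and to $e^{-i\pi\theta}$ on $M\setminus V$ is continuous. Since $H^1=0$, it equals $e^{i\lambda}$ for a continuous real function $\lambda$. Then $\lambda-\pi\theta$ is constant on $\overline V$ and $\lambda+\pi\theta$ is constant on $M\setminus V$. So $\theta$ is constant on $C$, a contradiction. ∎

From now on $\varphi$ is admissible. It has no fixed points or periodic orbits. Hence $\tau_g$ is determined by $g\in\mathcal O(\varphi)$, and $\tau_{fg}=\tau_f\circ g+\tau_g$. For $x\in X$ put
$$g_x(s)=s+\tau_g(\varphi_sx),\qquad\text{so that}\qquad g(\varphi_sx)=\varphi_{g_x(s)}x .$$
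The map $g_x\colon\mathbb R\to\mathbb R$ is continuous and injective with bounded displacement. So $g\mapsto g_x$ is a homomorphism to $\mathrm{Homeo}_+(\mathbb R)$. In particular, all nonzero powers of $g$ have the same fixed set $\{\tau_g=0\}$.

A *flow box* is a smooth chart $D\times J$, with $D$ an open disc and $J$ an open interval, in which the flow is translation in the second coordinate. Every compact orbit segment lies in a flow box.

## 3. Proof of Theorem C

**Proposition 3.1.** *Let $H\le\mathcal O(\varphi)$ be free of rank two, and let $M$ be a minimal set of $\varphi$. Then some point of $M$ has a noncyclic stabilizer in $H$.*

*Proof.* Suppose all these stabilizers are cyclic, possibly trivial. Write $\operatorname{Fix}(h)$ for the fixed set of $h$ in $M$. Then:

$(*)$ If two nontrivial elements of $H$ have a common fixed point in $M$, they commute and have the same fixed set.

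Choose a flow orbit $L\subset M$ and identify it with $\mathbb R$, with the usual order and topology. The group $H$ acts on $L$ without a global fixed point.

*Step 1: there is a nonempty closed invariant set $\Lambda\subset L$ contained in the closure of every $H$-orbit in $L$.*

This is standard. Every $H$-orbit is unbounded in both directions, so it meets the compact interval spanned by the images of $0$ under the generators and their inverses. Zorn's lemma therefore gives a minimal nonempty closed invariant set $\Lambda$.

If $\Lambda$ were discrete, $H$ would act on $\Lambda\cong\mathbb Z$ by shifts and $H'$ would fix it pointwise. This is excluded, so by minimality $\Lambda$ is perfect.

Orbits of points of $\Lambda$ are dense in $\Lambda$. Suppose instead that $y$ lies in a gap $(y_0,y_1)$ of $\Lambda$. Each $u\in\Lambda$ is a limit of distinct points $h_ny_0$. The gaps $h_n(y_0,y_1)$ are disjoint, so their lengths tend to zero and $h_ny\to u$.

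*Step 2: there are $g\in H$ and $u,v\in\Lambda$ with $\tau_g(u)>0>\tau_g(v)$.*

By Hölder's theorem [Gh], a group acting freely on the line is abelian. So some $g_1\neq1$ fixes a point of $L$. Passing to an endpoint of a gap if necessary, $g_1$ fixes a point $u\in\Lambda$.

Choose a conjugate $g_2$ of $g_1$ that does not commute with $g_1$. It fixes a point $v\in\Lambda$. By $(*)$, $g_2$ moves $u$ and $g_1$ moves $v$. After inverting them if necessary, $g_2u>u$ and $g_1v>v$. Then $g=g_1^{-1}g_2$ satisfies $gu>u$ and $gv<v$.

*Step 3: a connected wall.*

The set $\operatorname{Fix}(g)$ separates $u$ from $v$ in $M$. Take $M=U\sqcup C\sqcup V$ from Lemma 2.2, with $C\subset\operatorname{Fix}(g)$ connected. By $(*)$, each $h\in H$ fixes either all of $C$ or no point of $C$. Therefore:

$(**)$ For every $h\in H$, the sign of $\tau_h$ (positive, zero or negative) is constant on $C$.

*Step 4: the contradiction.*

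Each half of $L$ is dense in $M$, so it meets both $U$ and $V$, and hence $C$. Let $(p,p')\subset U$ and $(q,q')\subset V$ be the components of $L\setminus C$ containing $u$ and $v$. Their endpoints lie in $C$. By Step 1 there are $h_1,h_2\in H$ with
$$h_1p\in(p,p'),\qquad h_2q\in(q,q').$$
By $(**)$, both elements move both $p$ and $q$ to the right. By $(**)$ applied to $h_2^{-1}h_1$, one of the two elements is less than or equal to the other at both $p$ and $q$. Call it $h$. Then $hp\in(p,p')\subset U$ and $hq\in(q,q')\subset V$.

The connected set $hC$ thus meets both $U$ and $V$, so it meets $C$. Hence $g$ and $hgh^{-1}$ have a common fixed point, and they commute by $(*)$. By (F2) and (F1), $h$ and $g$ are nonzero powers of one element. So $h$ fixes $p$, contradicting $hp>p$. ∎

For the rest of this section, $\Gamma\le\mathcal O(\varphi)$ has local relations. Neighbourhoods are taken in $X$.

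**Lemma 3.2.** *Let a free subgroup $H\le\Gamma$ fix a compact set $Z$ pointwise. The elements of $H$ equal to the identity near $Z$ form a nontrivial normal subgroup of $H$.*

*Proof.* For $Y\subset Z$, let $N_Y$ consist of the elements of $H$ equal to the identity on some neighbourhood of $Y$. It is normal because $H$ fixes $Y$ pointwise. By local relations, each point of $Z$ has a relatively open neighbourhood $Y$ in $Z$ with $N_Y\ne1$. Take a finite subcover and apply (F3). ∎

**Proposition 3.3.** *No free subgroup $H\le\Gamma$ acts trivially on an open set $O$ that meets every minimal set of $\varphi$.*

*Proof.* Suppose $H$ does, and fix $x\in X$. The forward and backward limit sets of $x$ contain minimal sets. So there are $a<0<b$ such that the segment $I=\varphi_{[a,b]}(x)$ has both endpoints in $O$. This segment is $H$-invariant.

We first show that the action on $I$ has nontrivial kernel. Let $Z$ be the set of points of $I$ fixed by all of $H$. By Lemma 3.2, some $n\ne1$ is the identity near $Z$. The support of $n$ in $I$ is a compact subset of the union of finitely many components $J_1,\dots,J_k$ of $I\setminus Z$.

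The group $H$ has no fixed point in $J_i$, so by Lemma 2.1 its action on $J_i$ has nontrivial kernel. Its action on $I\setminus\bigcup J_i$ has $n$ in its kernel. By (F3), the kernel $K$ of the action on $I$ is nontrivial, and hence nonabelian free.

Apply Lemma 3.2 to $K$ and $I$. Some nontrivial element of $H$ is the identity near $I$. It is therefore the identity on $\varphi_{[a,b]}(B_x)$, for a small neighbourhood $B_x$ of $x$. Shrink $B_x$ so that $\varphi_a(B_x)$ and $\varphi_b(B_x)$ lie in $O$. Then $\varphi_{[a,b]}(B_x)$ is $H$-invariant, so its pointwise stabilizer is a nontrivial *normal* subgroup of $H$.

Finitely many sets $B_x$ cover $X$. By (F3), a nontrivial element of $H$ is the identity on all of $X$, which is absurd. ∎

*Proof of Theorem C.* Let $M_1,\dots,M_r$ be the minimal sets, and suppose $H_0\le\Gamma$ is free of rank two. We choose rank-two subgroups $H_0\ge H_1\ge\dots\ge H_r$ inductively.

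By Proposition 3.1, some $p_i\in M_i$ has a nonabelian free stabilizer in $H_{i-1}$. By Lemma 3.2 and (F3), this stabilizer contains two noncommuting elements equal to the identity near $p_i$. Let $H_i$ be the group they generate.

Then $H_r$ acts trivially on a neighbourhood of $\{p_1,\dots,p_r\}$, contradicting Proposition 3.3. ∎

## 4. Diffeomorphisms

### 4.1. A differentiable group with local relations

Let $\mathcal A$ be the set of $g\in\mathcal O(\varphi)$ with the following two properties.

**(a)** Each $g_x$ is $C^1$, and $x\mapsto g_x'(0)$ is positive and continuous on $X$.

**(b)** There is $\kappa>0$ such that, for all $x$, every interval of length $\ell\le1$ contains an interval of length $\kappa\ell$ on which $g_x$ is affine.

Since $g_x'(s)=g_{\varphi_sx}'(0)$, property (a) makes the maps $g_x$ uniformly bi-Lipschitz. It follows that (b) passes to inverses, and to products by applying it twice. Property (a) does so by the chain rule. Thus $\mathcal A$ is a group.

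**Proposition 4.1.** *The group $\mathcal A$ has local relations.*

The idea is to look at $f$ and $g$ at the scale of their own displacement. There they are almost translations, so a bounded power of one of them carries any point into an interval where both are affine.

*Proof.* Let $f,g\in\mathcal A$ fix $p$, and let $\mathbb F$ be the free group on letters $\mathsf a,\mathsf b$. By (F1), we may replace $f,g$ by their images under two noncommuting words in $\mathbb F'$. So we may assume
$$f_p'(0)=g_p'(0)=1 .$$
Applying (b) twice, choose $\kappa$ such that every interval of length $\ell\le 1$ contains one of length $\kappa\ell$ on which $f_x$ and $g_x$ are both affine.

Fix a nontrivial $w\in\mathbb F''$, of length $k$. It is a law of the affine group of the line, because that group is metabelian. Fix an integer $R$ with $\kappa R\ge k+4$, and put
$$E=\{\mathsf a^j,\mathsf b^j:|j|\le R\}.$$
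For $e\in E$, let $N_e$ be the normal closure of $e^{-1}we$ **in $\mathbb F'$**. By (F3) there is a nontrivial $W\in\bigcap_{e\in E}N_e$. We claim that $W(f,g)$ is the identity near $p$.

Suppose not, and take $x_n\to p$ with $W(f,g)(x_n)\ne x_n$. The numbers
$$\delta_n=\max\big(|\tau_f(x_n)|,|\tau_g(x_n)|\big)$$
are positive and tend to $0$. Define actions $\rho_n$ of $\mathbb F$ on $\mathbb R$ by
$$\rho_n(\mathsf a)(s)=f_{x_n}(\delta_ns)/\delta_n,\qquad \rho_n(\mathsf b)(s)=g_{x_n}(\delta_ns)/\delta_n .$$
By (a), the derivatives of these two maps tend to $1$ locally uniformly. After passing to a subsequence, each $\rho_n(v)$ therefore converges locally uniformly to the translation by $\chi(v)$. Here $\chi\colon\mathbb F\to\mathbb R$ is a homomorphism with $\max(|\chi(\mathsf a)|,|\chi(\mathsf b)|)=1$.

For large $n$, the interval $[-R,R]$ contains an interval of length $2(k+4)$ on which $\rho_n(\mathsf a)$ and $\rho_n(\mathsf b)$ are affine. Pass to a subsequence along which the centres converge, to $c\in[-R,R]$. For large $n$ both maps are then affine on $[c-k-3,c+k+3]$.

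For large $n$, every point of $[c-2,c+2]$ stays in this larger interval while the $k$ letters of $w$ are applied. Since $w$ is a law of the affine group,
$$\rho_n(w)=\mathrm{id}\quad\text{on }[c-2,c+2].$$

Choose $e\in E$ with $|\chi(e)-c|\le1$. For each fixed $q\in\mathbb F'$ we have $\rho_n(eq)(0)\to\chi(e)$. So $\rho_n(q^{-1}e^{-1}weq)$ fixes $0$ for large $n$. The word $W\in N_e$ is a finite product of such conjugates and their inverses. Hence $\rho_n(W)(0)=0$ for large $n$. This says that $W(f,g)$ fixes $x_n$, a contradiction. ∎

### 4.2. The two generators

**Proposition 4.2.** *If $X$ carries an admissible flow, the conclusion of Theorem A holds for $X$.*

*Proof.* Put $\lambda=2^{-1/\alpha}<1/2$, and let $C_\lambda\subset[0,1]$ be the central Cantor set of ratio $\lambda$.

Every interval of length $\ell\le1$ contains an open interval of length $\lambda(1-2\lambda)\ell/3$ that misses $C_\lambda$. This is clear if its middle third misses $C_\lambda$. Otherwise it contains one of the intervals in the construction of $C_\lambda$, of length at least $\lambda\ell/3$, and we use the central gap of that interval.

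Let $\theta$ be the Cantor function of $C_\lambda$, extended by $0$ on the left and by $1$ on the right. It is $\alpha$-Hölder, and locally constant off $C_\lambda$. Set
$$\psi(s)=\int_{s-1}^{s}\big(\theta(r)-\theta(r-1)\big)\,dr .$$
Then $\psi$ is $C^{1+\alpha}$, positive on $(0,3)$ and zero elsewhere. Its derivative satisfies $|\psi'|\le1$ and is locally constant off three translates of $C_\lambda$.

Choose disjoint flow boxes $D_i\times(-1,4)$, one for each minimal set, with the central orbit segment lying in that minimal set. Choose smooth compactly supported functions $a_i\colon D_i\to[0,1/2]$, positive at the centres. Define
$$g(t,s)=\big(t,\ s+a_i(t)\psi(s)\big)$$
in the $i$-th box, and $g=\mathrm{id}$ elsewhere. This is a $C^{1+\alpha}$ diffeomorphism. It lies in $\mathcal A$ by the property of $C_\lambda$ just proved. The time-one map $\varphi_1$ also lies in $\mathcal A$. By Proposition 4.1 and Theorem C, the group $\Gamma=\langle\varphi_1,g\rangle$ has no free subgroup.

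Suppose $\mu$ is a $\Gamma$-invariant probability measure. Since $g$ preserves each box and the coordinate $s$ is bounded there,
$$\int_{D_i\times(-1,4)} a_i(t)\psi(s)\,d\mu=\int_{D_i\times(-1,4)}(s\circ g-s)\,d\mu=0 .$$
So the open set $O=\bigcup_i\{a_i>0\}\times(0,3)$ has measure zero.

The set $O$ meets every minimal set, so it meets every flow orbit, and it does so in segments of length $3$. Thus $X=\bigcup_{n\in\mathbb Z}\varphi_n(O)$. This gives $\mu(X)=0$, a contradiction. ∎

This proves Theorem A for $\Sigma$. On a product $\Sigma\times N$, let the group act trivially on $N$. An invariant measure would project to one on $\Sigma$, so there is none. Case 2 of Theorem A follows from Proposition 4.2 and Proposition 6.1 below.

## 5. Linnell's question

In this section $\varphi$ is the horocycle flow on $\Sigma$. Let $\mathcal P$ be the group of $g\in\mathcal O(\varphi)$ such that each $g_x$ is piecewise affine, with a bound independent of $x$ on the number of breakpoints in any unit interval.

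Flow orbits are dense, so $g\mapsto g_x$ embeds $\mathcal P$ in $\mathrm{Homeo}_+(\mathbb R)$. Hence $\mathcal P$ is left-orderable.

### 5.1. The group $\mathcal P$ has no free subgroup

We need a uniform version of the Brin–Squier theorem.

**Lemma 5.1.** *For each $k$ there is a nontrivial reduced word $w_k$ such that $w_k(f,g)=\mathrm{id}$ for all piecewise affine $f,g\in\mathrm{Homeo}_+(\mathbb R)$ with at most $k$ breakpoints each.*

*Proof.* Suppose not. By (F3), the nontrivial words of length at most $n$ have a common nontrivial consequence. So for each $n$ some such pair $(f_n,g_n)$ satisfies no relation of length at most $n$.

Take an ultraproduct along a nonprincipal ultrafilter. We obtain order-preserving bijections $f,g$ of an ordered field ${}^*\mathbb R$ which freely generate a group $H$. There is a finite set $B\subset{}^*\mathbb R$ such that $f$ and $g$ are affine on each convex set that misses $B$.

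The convex hulls of the $H$-orbits partition ${}^*\mathbb R$ into invariant convex sets $\Omega$. If $\Omega$ is a point or misses $B$, then $H''$ acts trivially on it. Only finitely many other sets $\Omega$ remain, and each satisfies the first hypothesis of Lemma 2.1.

Fix one of them, and fix $1\ne w\in H''$. If $y\in\Omega$ is large enough, its successive images under the letters of $w$ all exceed $\max(B\cap\Omega)$. On that part of $\Omega$ both generators are affine, so $wy=y$. The same holds if $y\in\Omega$ is small enough. By Lemma 2.1, the action on $\Omega$ has nontrivial kernel.

By (F3), these finitely many kernels and $H''$ have a nontrivial common element. It acts trivially on ${}^*\mathbb R$, a contradiction. ∎

**Corollary 5.2.** *The group $\mathcal P$ has no free subgroup.*

*Proof.* Let $f,g\in\mathcal P$ fix $p$. Restrict $f_x$ and $g_x$ to $[-1,1]$, and extend them to $\mathbb R$ without new breakpoints. The extensions have at most $k$ breakpoints, with $k$ independent of $x$.

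For $x$ near $p$, the successive images of $0$ under the letters of $w_k(f_x,g_x)$ stay in $[-1,1]$. So $w_k(f,g)$ fixes $x$, by Lemma 5.1. Thus $\mathcal P$ has local relations, and Theorem C applies. ∎

### 5.2. A finitely generated subgroup with finite abelianization

We start with a finite set $S\subset\mathcal P$ and add finitely many elements that force every homomorphism to $\mathbb R$ to vanish.

**Trapezoids.** For real numbers with $0\le3a\le v-u$, put
$$T(u,v,a)(s)=s+\max\Big(0,\ \min\big(s-u,\ a,\ \tfrac{v-s}{2}\big)\Big).$$
This homeomorphism is the identity outside $[u,v]$. It has slope $2$ on $[u,u+a]$, translates $[u+a,v-2a]$ by $a$, and has slope $1/2$ on $[v-2a,v]$. Direct substitution gives two identities:
$$T(u,v,a+b)=T(u+2a,v-a,b)\,T(u,v,a)\tag{1}$$
when $a,b\ge0$ and $3(a+b)\le v-u$, and
$$T(u,v,a)=T(u,m,a)\,T(m,v,a)\,T(m-2a,m+a,a)\tag{2}$$
when $3a\le\min(m-u,v-m)$.

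Now work in a flow box $D\times J$ with coordinates $(t,s)$. Let $a\ge0$ be a continuous, compactly supported function on $D$. Let $u,v\colon\operatorname{supp}a\to J$ be continuous, with $3a\le v-u$. Applying the formula for each $t$, and the identity elsewhere, defines a **trapezoid** $T(u,v,a)\in\mathcal P$. Its **carrier** is the compact set
$$\{(t,s):t\in\operatorname{supp}a,\ u(t)\le s\le v(t)\}.$$
We call the trapezoid **flat** if $100a\le v-u$, and **triangular** if $3a=v-u$.

**Copies of Thompson's group.** Realize Thompson's group $F$ as the group of piecewise affine homeomorphisms of $\mathbb R$ supported in $[-4,4]$, with dyadic breakpoints and with slopes powers of $2$. It is generated by two elements, and $F'$ consists of the elements equal to the identity near $\pm4$ [CFP].

Let $a$ be as above, and let $c$ be continuous on $\operatorname{supp}a$ with $c\pm4a\in J$. Let $f\in F$ act by
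$$(t,s)\mapsto\Big(t,\ c(t)+a(t)\,f\big(\tfrac{s-c(t)}{a(t)}\big)\Big)$$
where $a(t)>0$, and trivially elsewhere. The displacement is at most $8a(t)$, so this map is continuous. We obtain a homomorphism $F\to\mathcal P$, whose image we call $F(c,a)$. A triangular trapezoid $T(u,u+3a,a)$ belongs to $F(u,a)$.

We also write $h_c(t,s)=\big(t,\frac{s+c(t)}2\big)$ for the homothety of ratio $1/2$ centred at $c$.

**The set $S$.** Put $\varepsilon=1/100$. Choose finitely many flow boxes $D_i\times(-30,30)$, and relatively compact open sets $D_i'\subset D_i$, such that the **cores** $D_i'\times(-\varepsilon,\varepsilon)$ cover $\Sigma$. Choose continuous, compactly supported functions $\eta_i\colon D_i\to[0,1]$ equal to $1$ on $D_i'$. Let $S$ consist of the trapezoids
$$A_i=T(-20,3,3\eta_i),\qquad B_i=T(-20,20,\eta_i/2).$$
Over $D_i'$, the map $A_i$ is $s\mapsto(s+3)/2$ on $[-3,3]$, and $B_i$ is $s\mapsto s+1/2$ on $[-19,19]$. Hence
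$$B_i^{\,c-3}A_i=h_c\quad\text{on }D_i'\times[-3,3],\qquad c\in\{-1,0,1\}.\tag{3}$$

**Null sets.** Call a finite set $E\subset\mathcal P$ **null** if every homomorphism $\langle S\cup E\rangle\to\mathbb R$ vanishes on $E$. A finite union of null sets is null. Adjoining an element of $\langle E\rangle$ to a null set $E$ leaves it null. So the union $N$ of all null sets is a subgroup of $\mathcal P$. Our goal is to prove $S\subset N$.

Say that $h_c$ is **available** on a set if some element of $\langle S\cup N\rangle$ agrees with $h_c$ on that set. Any finite number of elements of $\langle S\cup N\rangle$ lie in $\langle S\cup E\rangle$ for a single null set $E$.

**Lemma 5.3.**

(i) *If $h_c$ is available on $\{t\in\operatorname{supp}a,\ |s-c|\le4a\}$, then $F(c,a)\subset N$.*

(ii) *Let $P=T(u,v,a)$ be flat, and put $m=(u+v)/2$. If $h_u,h_m,h_v$ are available on $\{t\in\operatorname{supp}a,\ u-4a\le s\le v+4a\}$, then $P\in N$.*

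*Proof.* (i) Choose a null set $E$ such that $\langle S\cup E\rangle$ contains an element realizing $h_c$. This element conjugates $F(c,a)$ onto $F(c,a/2)$, which lies in the commutator subgroup of $F(c,a)$. So $E$ together with two generators of $F(c,a)$ is null.

(ii) The elements realizing $h_u$ and $h_v$ conjugate $P$ to
$$P_1=T(u,m,a/2)\qquad\text{and}\qquad P_2=T(m,v,a/2).$$
Fix $t$ with $a(t)>0$, and consider the three disjoint intervals $[c-4a,c+4a]$ for $c\in\{u,m,v\}$. Outside them, $P$ and $(P_1P_2)^2$ agree: both translate by $a$ inside $[u,v]$, and both are the identity outside $[u,v]$.

Near each $c$, use the coordinate $\sigma=(s-c)/a$. For $|\sigma|\le20$, the maps $P,P_1,P_2$ are given by dyadic piecewise affine formulas that do not depend on $t$, by flatness. Hence
$$(P_1P_2)^{-2}P\in F(u,a)\,F(m,a)\,F(v,a).$$

By (i), there is a null set $E$ that contains this element and is such that $\langle S\cup E\rangle$ contains both conjugating elements. Any homomorphism $\chi\colon\langle S\cup E\cup\{P\}\rangle\to\mathbb R$ then satisfies
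$$\chi(P)=2\chi(P_1)+2\chi(P_2)=4\chi(P).$$
So $\chi(P)=0$, and $E\cup\{P\}$ is null. ∎

**Lemma 5.4.** *A flat or triangular trapezoid of the $i$-th box whose carrier lies in the $i$-th core belongs to $N$.*

*Proof.* Let $b$ be continuous and compactly supported in $D_i'$, with $0\le b\le1/50$. By (3) and Lemma 5.3(ii), we have $T(-1,1,b)\in N$. For $|s|\le1/2$ this map translates by $b(t)$.

Now let $c$ be continuous and compactly supported in $D_i'$, with $|c|\le\varepsilon$. Write $c_\pm=\max(\pm c,0)$. The element
$$T(-1,1,c_+/2)\;T(-1,1,c_-/2)^{-1}\;B_i^{-3}A_i$$
agrees with $h_c$ on $D_i'\times[-1/2,1/2]$. So $h_c$ is available there.

For a trapezoid as in the statement, the functions $u$, $v$ and $(u+v)/2$ extend from $\operatorname{supp}a$ to such functions $c$, by Tietze's theorem. Also $a\le\varepsilon$. Apply Lemma 5.3(i) in the triangular case and Lemma 5.3(ii) in the flat case. ∎

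**Lemma 5.5.** *$S\subset N$.*

*Proof.* Let $T(u,v,a)\in S$. Here $u$ and $v$ are constants, $a\le3$, and $14\le v-u-3a\le v-u\le40$. We first write this element as a product of flat and triangular trapezoids with small carriers.

Fix a large integer $n$. Take a finite partition of unity $(\rho_l)$ on $\operatorname{supp}a$ whose supports have diameter less than $1/n$. Let $a_1,a_2,\dots$ be the list of functions $\big(a\rho_l/(300n)\big)_l$, repeated $300n$ times. Then $\sum_j a_j=a$ and $a_j\le1/(100n)$.

Put $b_j=a_1+\dots+a_{j-1}$. By (1), $T(u,v,a)$ is a product of the trapezoids
$$T(u+2b_j,\ v-b_j,\ a_j).$$
Each $b_j$ is within $1/(100n)$ of $ra$ for some constant $r\in[0,1]$. Since $a$ is uniformly continuous, the oscillation of $b_j$ on $\operatorname{supp}a_j$ tends to zero as $n\to\infty$, uniformly in $j$.

Use (2) to cut each of these trapezoids into $n$ trapezoids of equal length and $n-1$ triangular ones. The equal lengths lie between $14/n$ and $40/n$, so those $n$ pieces are flat. All the new carriers lie in the original carrier, and their diameters tend to zero uniformly as $n\to\infty$.

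Each point of the original carrier has a product neighbourhood contained in some core. If this neighbourhood is small, the change to the coordinates of that core has the form $(t,s)\mapsto(\gamma(t),s+\sigma(t))$, with $\gamma$ an open embedding. Such a change takes flat trapezoids to flat trapezoids, and triangular ones to triangular ones.

By the Lebesgue number lemma, for large $n$ each small carrier lies in one of these neighbourhoods. Lemma 5.4 then shows that every factor lies in $N$. ∎

*Proof of Theorem B.* By Lemma 5.5 there is a null set $E\supset S$. The group $\langle E\rangle$ is finitely generated and has no nonzero homomorphism to $\mathbb R$. It is a nontrivial subgroup of $\mathcal P$, so it is left-orderable and infinite. By Corollary 5.2 it has no free subgroup. ∎

## 6. Admissible flows in high dimension

The following proposition completes the proof of Theorem A.

**Proposition 6.1.** *Every closed connected manifold $X$ of dimension $n\ge6$ with zero Euler characteristic carries an admissible flow.*

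*Proof.* We follow Wilson [Wi], with $\Sigma$ in place of a torus.

*The plug.* The manifold $\Sigma$ embeds smoothly in $\mathbb R^5$ [Wa]. Its normal bundle is an oriented plane bundle, and is trivial because $H^2(\Sigma;\mathbb Z)=0$. So $\Sigma\times B$ embeds in $\mathbb R^{n-1}$, where $B$ is the closed unit ball of $\mathbb R^{n-4}$.

Let $Z$ be the horocycle vector field. On $\Sigma\times B\times[-2,2]$, with coordinates $(x,y,z)$, define
$$Y=b(y,z)\,(Z-y\cdot\partial_y)+c(y,z)\,\partial_z ,$$
where $b$ and $c$ are smooth and satisfy:

- $b$ is odd in $z$, and $c$ is even in $z$;
- $b=0$ and $c=1$ near the boundary;
- $c>0$ except at $(0,\pm1)$;
- $b=1$ and $c=|y|^2+(z+1)^2$ near $(0,-1)$.

This field has three properties.

First, $z$ increases strictly off the two sets $\Sigma\times\{0\}\times\{\pm1\}$, on which $Y=\mp Z$. These are therefore the only minimal sets in the plug.

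Second, the reflection $z\mapsto-z$ reverses $Y$. So an orbit entering at the bottom either stays in the plug forever or exits directly above its entry point.

Third, a nonempty open set of entering orbits stays forever. Indeed, for small $\delta$ the open set
$$\{\,|y|<\delta,\ -\delta<z+1<-|y|^2\,\}$$
is forward invariant. In it $|y|$ does not increase and $z$ increases. Where $z+1=-|y|^2\ne0$, the derivative of $z+1+|y|^2$ along $Y$ is $|y|^4-|y|^2<0$. The remaining part of that boundary is the invariant set $\{y=0,\ z=-1\}$, which cannot be reached in finite time. Orbits entering with $y=0$ reach this open set, and so do nearby orbits.

*Insertion.* Take a nonvanishing vector field on $X$. Choose finitely many disjoint compact transverse discs $D_j$, and compact subdiscs $D_j^0\subset\operatorname{int}D_j$, such that every forward orbit meets some $D_j^0$. To obtain disjoint discs, start with any finite family meeting every forward orbit. Treat its members in turn, covering each by small discs and pushing these along the flow by small distinct times so as to avoid the discs already chosen.

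After rescaling the field, the $D_j$ are the bottoms of disjoint boxes $D_j\times[-2,2]$ in which the field is $\partial_z$. Embed $\Sigma\times B$ in $\operatorname{int}D_j$. After composing with a diffeomorphism of the open disc, we may assume that the trapped open set contains $D_j^0$. Replace $\partial_z$ by $Y$ on each copy of the plug.

By the second and third properties, every forward orbit of the new field eventually stays in one plug. By the first, the minimal sets are finitely many copies of $\Sigma$. So the new flow is admissible. ∎

## 7. Two remarks

The hypothesis $H^1=0$ cannot be dropped from Theorem C. For a suspension flow with constant return time, the lifts to $\mathbb R$ of piecewise affine circle homeomorphisms act along the orbits, and they contain free subgroups.

The construction of Section 4 stops below $C^2$, because a $C^2$ map of the line that is locally affine on a dense open set is affine. Theorem C itself has no regularity hypothesis. For smooth subgroups of $\mathcal O(\varphi)$, it reduces the existence of a free subgroup to the same question for the groups of germs at points.
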